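\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\textbf{Remark}}
\numberwithin{equation}{thm}
\newcommand{\newpara}{\medskip\noindent\refstepcounter{thm}{\bf(\thethm)\;}}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Td}{\mathrm{Td}}
\DeclareMathOperator{\ord}{ord}
\newcommand{\vp}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
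\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{\textbf{The Exact Stable Range for Chow Groups of Quadrics in Arbitrary Characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $p\ge 1$ put $N(p)=\max_{i\ge 0}2^{i+1}(p+2-2^i)$. Let $X$ be a smooth projective quadric over a field of any characteristic, two included. We show that $\CH^p(X)$ is generated by the class of a linear section, and so is torsion free, as soon as the quadratic form defining $X$ has dimension greater than $N(p)$. This bound is optimal for every $p$ and in every characteristic. The theorem extends to all codimensions the vanishing results of Karpenko and of Hu, Laghribi and Sun.
\end{abstract}

\medskip

\noindent{\bf MSC classification 2020:} 11E04, 14C25, 14F42, 55N22

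\section{Introduction}

The Chow groups of a smooth hypersurface are expected to resemble those of the ambient projective space when the codimension is small compared with the dimension. With integral coefficients and over an arbitrary field $k$, this is a delicate matter even in degree two, because of torsion.

Let $X_\vp$ be the projective quadric of a nondegenerate quadratic form $\vp$ over $k$, and let $h\in\CH^1(X_\vp)$ be the hyperplane class. The group $\CH^p(X_\vp)$ is called \emph{elementary} if $h^p$ generates it. For $\dim\vp>2p+2$ this is the same as being torsion free. The question is how large $\dim\vp$ must be to guarantee this property. The closest earlier results are the following.

\begin{enumerate}
\item In characteristic $\neq2$, Karpenko proved that $\CH^p(X_\vp)$ is elementary for $p=2,\,3,\,4$ when $\dim\vp$ exceeds $8,\,12,\,24$ respectively (\cite{Kar90}, \cite{Kar95}). His stabilization conjecture predicts such a threshold for every $p$, and he proposed the value $4p$ (\cite{Kar91}, \cite{Kar95}).
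\item In characteristic $2$, the bound for $p=2$ is due to Barry, Chapman and Laghribi (\cite[Thm.\;A.1]{BCL}), and the bound for $p=3$ to Hu, Laghribi and Sun (\cite[Thm.\;7.11]{HLS}). Like Karpenko's, the latter proof goes through Rost's theorem on $14$-dimensional forms.
\item In characteristic $0$, Sechin and Semenov used Morava $K$-theory to control the torsion in higher codimension for forms lying in a high power of the fundamental ideal (\cite{SS}).
\end{enumerate}

In this paper we find the threshold for all $p$ and in all characteristics. It is
\[
N(p):=\max_{i\ge0}\;2^{i+1}\,(p+2-2^i)\,.
\]
That is, \emph{$\CH^p(X_\vp)$ is elementary whenever $\dim\vp>N(p)$} (Theorem\;\ref{main}), and \emph{over some extension of any given field there is a form of dimension $N(p)$ for which it is not} (Theorem\;\ref{sharp}). One has $\frac49(p+2)^2\le N(p)\le\frac12(p+2)^2$, and the first values are
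\[
\begin{array}{c|cccccccccccc}
p&1&2&3&4&5&6&7&8&9&10&11&12\\ \hline
N(p)&4&8&12&16&24&32&40&48&56&64&80&96
\end{array}
\]
For $p=3$ we recover \cite[Thm.\;7.11]{HLS} without Rost's theorem. For $p=4$ the bound $24$ drops to $16$ and now holds in characteristic $2$ too. The stabilization conjecture is true, and $4p$ is the correct threshold exactly for $p\le4$. We do not study the size of the torsion below the threshold.

The proof uses algebraic cobordism. A nonelementary cycle gives a cobordism class $x$ on the punctured affine cone over $X_\vp$. For $q=2^l$, the cyclic $q$-th power of $x$ lives on the cone of the tensor product of $\vp$ with the regular representation of $\mu_q$. This product is the sum of $\vp\bot\vp$ and an equivariantly hyperbolic form. As a result the power of $x$ is divisible by a high power of an Euler class (Prop.\;\ref{div}). On the other hand, Quillen's formula (\cite{Qui}) expresses its order of vanishing in terms of $p$. Letting $l$ grow, we get an inequality between $\dim\vp$ and $p$ (Prop.\;\ref{ineq}). Both theorems come from applying this inequality to the products of $\vp$ with generic Pfister forms.

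Our passage from Chow groups to cobordism follows the work of Vishik and Sechin on cobordism as a module over the Lazard ring (\cite{Vis}, \cite{Sec}). The link between power operations and torsion points of formal groups is familiar from Ando's work (\cite{And}). In characteristic $2$ we rely on the Hopkins--Morel isomorphism proved in the recent preprint \cite{BHop} of Bachmann and Hopkins. The required power operation is then built in the appendix by specialization from characteristic $0$, as was done for Steenrod operations in \cite{Pri} and \cite{AE}. For other work on power operations in algebraic cobordism, see \cite{Tau} and, at the characteristic, the sketch in \cite{JS}.

\medskip

\noindent{\bf Notation.} The field $k$ is arbitrary, and varieties are quasi-projective. Our terminology for quadratic forms is that of \cite{EKM}. In particular, a form of dimension $\ge3$ is nondegenerate if and only if its quadric is smooth.

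\section{Preliminaries on algebraic cobordism}

\newpara\label{cob} For a smooth variety $Y$ put $A^i(Y)=\MGL^{2i,i}(Y)\otimes\Z_{(2)}$ and $A(Y)=\bigoplus_iA^i(Y)$. We call $i$ the codimension. We use the standard properties of an oriented theory: homotopy invariance, Chern classes, the projective bundle theorem, Gysin sequences and the excess intersection formula (\cite{Deg}).

The ring $A(Y)$ is an algebra over the $2$-localized Lazard ring $L$, whose elements of dimension $i$ have codimension $-i$. We write $x+_Fy$ for the universal formal group law and $[i](x)$ for its $i$-series. The Landweber--Novikov operations $S_\alpha$ act on $L$ and on $A(Y)$ and satisfy the Cartan formula. Here $S_0$ is the identity, and $S_\alpha$ raises the codimension if $\alpha\neq0$.

\newpara\label{laz} Let $v_n\in L$ be the coefficient of $x^{2^n}$ in $[2](x)$. It has dimension $2^n-1$, and $v_0=2$. Put
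\[
I_n=(v_0,\dots,v_{n-1})\,,\qquad \La_n=L/I_n\,.
\]
Thus $\La_0=L$, and for $n\ge1$ the ring $\La_n$ is a polynomial ring over $\F_2$ having $v_n,v_{n+1},\dots$ among its variables. Over $\La_n$, the series $[2](x)$ is a power series in $x^{2^n}$. We need three classical facts (\cite{Lan}, \cite{Sto}).

\begin{enumerate}
\item The ideal $I_n$ is stable under the $S_\alpha$. For $n\ge1$, the elements of $\La_n$ killed by all $S_\alpha$ with $\alpha\ne0$ form the subring $\F_2[v_n]$.
\item The ideal $\bigcup_nI_n$ consists of the classes whose Chern numbers are all even. Hence it contains every proper homogeneous ideal of $L$ stable under the $S_\alpha$.
\item (Hattori--Stong) Let $\Td:L\to\Z_{(2)}$ be the Todd genus and let $c\in L$ be homogeneous. If $2^m$ divides $\Td(S_\alpha c)$ for all $\alpha$, then $2^m$ divides $c$.
\end{enumerate}

\newpara\label{HM} Let $a_i$ be a polynomial generator of dimension $i$ of the integral Lazard ring. The Hopkins--Morel isomorphism states that
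\[
\MGL/(a_1,a_2,\dots)\simeq H\Z\,.
\]
It holds over every base scheme by \cite[Thm.\;7.2]{BHop}. If $\mathrm{char}(k)\ne2$ we use it only $2$-locally over fields, where it is proved in \cite{Hoy15}.

Put $\MGL_m=\MGL/(a_1^m,\dots,a_m^m,a_{m+1},a_{m+2},\dots)$. These $\MGL$-modules form a tower, and each is a finite iterated extension of spectra $\Sigma^{2i,i}H\Z$ with $i\ge0$. Over a field, the fiber of $\MGL\to\MGL_m$ is $m$-connective for the homotopy $t$-structure. So $\MGL=\lim_m\MGL_m$, and any given cohomology group of a smooth variety, with or without supports, is the same for $\MGL$ and for $\MGL_m$ with $m$ large.

\medskip

The last assertion of the next proposition is due to Vishik in characteristic $0$ (\cite{Vis}).

\begin{prop}\label{basic}
Let $Y$ be a smooth $k$-variety.
\begin{enumerate}
\item $A^i(Y)=0$ for $i>\dim Y$, and $A(Y)\to A(U)$ is onto for every open $U\subseteq Y$.
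\item $A(Y)\otimes_L\Z_{(2)}=\CH^*(Y)\otimes\Z_{(2)}$.
\item $\Tor_1^L(A(Y),\Z_{(2)})$ vanishes in codimensions $\le0$.
\end{enumerate}
\end{prop}
\begin{proof}
The motivic cohomology $H^{a,b}$ of $Y$ with supports in a closed subset vanishes if $a>2b$ or $a-b>\dim Y$. By \eqref{HM} the same holds for $\MGL^{a,b}$. This gives (1).

The Koszul filtration of $\MGL/(a_1,a_2,\dots)$ yields a spectral sequence
\[
E^2_{u,c}=\Tor^L_u\bigl(\MGL^{2*-c,*}(Y)\otimes\Z_{(2)},\,\Z_{(2)}\bigr)\Longrightarrow H^{2*-u-c,*}(Y,\Z_{(2)})\,,
\]
which lies in the first quadrant by the vanishing just noted. The term $E^2_{0,0}$ gives (2). In codimension $w$, the term $E^2_{1,0}$ is a quotient of $H^{2w-1,w}(Y,\Z_{(2)})$, and this group is zero for $w\le0$.
\end{proof}

By (1), the graded Nakayama lemma applies to $A(Y)$. So any homogeneous lifts of generators of $\CH^*(Y)$ generate $A(Y)$ over $L$. It also follows that $A(\mathrm{Spec}\,k)=L$, and that $A(Y')=A(Y)/(c_1)$ if $Y'\to Y$ is a $\Gm$-torsor with first Chern class $c_1$.

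\begin{lemma}\label{finite}
Let $U$ be a vector bundle over a smooth variety $Y$. Suppose that $\eta\in A(U)$ vanishes outside a closed subset $Z$ which is finite over $Y$. Then the restriction of $\eta$ to the zero section is divisible by the top Chern class of $U$.
\end{lemma}
\begin{proof}
The set $Z$ is closed in $P=\bP(U\oplus1)$. By Mayer--Vietoris, $\eta$ extends to a class on $P$ that vanishes on $P\setminus Z$, hence on $\bP(U)$. By the projective bundle theorem this class is a multiple of the class of the zero section. Now use the self-intersection formula.
\end{proof}

\newpara\label{equiv} Let $G=\mu_{q_1}\times\dots\times\mu_{q_d}\subseteq\Gm^d$ and $E_r=\A^r\setminus\{0\}$. The group scheme $G$ acts freely on $E_r^d$ by scalars. For a smooth $G$-variety $Y$ put
\[
A_G(Y;r)=A\bigl((Y\times E_r^d)/G\bigr)\,.
\]
Let $t_1,\dots,t_d$ be the first Chern classes of the coordinate characters. They satisfy $t_i^r=0$. The restriction $A_G(Y;r+1)\to A_G(Y;r)$ is onto, because $E_r\times\A^1$ is open in $E_{r+1}$. We write $A_G(Y)$ for the degreewise inverse limit. Since $E_r/\mu_q$ is a $\Gm$-torsor over $\bP^{r-1}$, for the trivial action on $Y$ we have
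\begin{equation}\label{trivial}
A_G(Y;r)=A(Y)[t_1,\dots,t_d]\big/\bigl(t_i^r,\,[q_i](t_i)\bigr)\,.
\end{equation}
For $G=\mu_2$ we write $s$ instead of $t_1$.

\begin{lemma}\label{gen}
\begin{enumerate}
\item $A_G(Y;r)/(t_1,\dots,t_d)=A\bigl((Y\times\Gm^d)/G\bigr)$.
\item Let $G=\mu_q$ with $q=2^l$, or $G=\mu_2\times\mu_2$. Let $G$ act on a smooth $\mu_2$-variety $Y$ through a surjection $\chi:G\to\mu_2$. Then the $L[t_1,\dots,t_d]$-module $A_G(Y;r)$ is generated by classes pulled back from $A_{\mu_2}(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The left side is $A$ of the $\Gm^d$-torsor $(Y\times E_r^d\times\Gm^d)/G$. This variety is isomorphic to $\bigl((Y\times\Gm^d)/G\bigr)\times E_r^d$, and a factor $E_r$ does not change $A$.

(2) Extend $\chi$ to one of the characters $\tau^{q/2}$, $\tau_1$, $\tau_2$, $\tau_1\tau_2$ of $\Gm^d$. Raising coordinates to the power $q/2$, projecting, or taking tensor products gives an equivariant map $E_r^d\to E_{r'}$. This defines the pullback, which sends $s$ to $c_1(\chi)$. Modulo the $t_i$ it becomes the pullback along $(Y\times\Gm^d)/G\to(Y\times\Gm)/\mu_2$. This morphism is an isomorphism or a $\Gm$-torsor, so it induces a surjection on $A$. As the $t_i$ are nilpotent, the claim follows.
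\end{proof}

\section{Cyclic power operations}

\newpara\label{weil} Let $q=2^l$ with $l\ge1$. For a smooth morphism $Z\to T$ of smooth varieties, let
\[
R(Z)=\underline{\mathrm{Mor}}_{\,T}(\mu_q\times T,\,Z)
\]
be the scheme of $T$-morphisms. It is a Weil restriction along a finite flat map, so it is a smooth variety, and the functor $R$ preserves smooth morphisms, open immersions and fiber products. The group $\mu_q$ acts on $R(Z)$ by translation and fixes the subvariety $Z$ of constant maps. In $L[[t]]$ we put
\[
\gamma=\prod_{0<i<q}[i](t)\,,\qquad e=\prod_{0<i<q/2}[i](t)\,.
\]

\begin{prop}\label{power}
Let $x\in A^w(Z)$ with $w\ge1$. There is an integer $m\ge0$ such that for every $r$ some class $\xi\in A_{\mu_q}(R(Z);r)$ satisfies
\[
\gamma^m\cdot\xi|_Z\equiv\gamma^{m+w}x
\]
modulo the $L[t]$-submodule of $A_{\mu_q}(Z;r)$ generated by $A^{>w}(Z)$.
\end{prop}
\begin{proof}
After multiplying $x$ by an odd integer we may assume $x\in\MGL^{2w,w}(Z)$. By continuity, $x$ is pulled back along a morphism $Z\to Z_0$ to a smooth variety over the prime field. This induces an equivariant morphism $R(Z)\to R(Z_0)$, the target being formed over the prime field. So we may assume that $k$ is a prime field and $T=\mathrm{Spec}\,k$.

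The case $k=\F_2$ is treated in the appendix. Suppose $k\ne\F_2$. Then $\pi:E_r\to B:=E_r/\mu_q$ is finite \'etale, and
\[
\cR(Z):=(R(Z)\times E_r)/\mu_q
\]
is the Weil restriction of $Z\times E_r$ along $\pi$. Let $W_w=\Omega^\infty\Sigma^{2w,w}\MGL$. By \cite[\S\,16]{BHoy}, $\MGL$ is a normed spectrum, with norms induced by the Weil restriction of Thom spaces. Taking the norm along $\pi$ therefore gives a map of presheaves of spaces
\begin{equation}\label{norm}
W_w(Z)\lra W_{qw}(\cR(Z))\,.
\end{equation}
Restriction to $Z\times B\subseteq\cR(Z)$ gives the total power operation $P$, which is defined on the cohomology of any pointed motivic space. It is natural and multiplicative. It multiplies the Thom class of a vector bundle with Chern roots $x_j$ by the Euler class $\prod_j\prod_{0<i<q}\bigl(x_j+_F[i](t)\bigr)$.

We now repeat Quillen's computation. Let $Y$ be a compact motivic space and $y\in\MGL^{2w,w}(Y)$. For some $m$, the suspension $\Sigma^{2m,m}y$ is pulled back from the Thom class of the tautological bundle of rank $m+w$ on a Grassmannian. The Euler class above is then $\gamma^{m+w}$ plus terms of positive degree in the Chern classes. Since $P(\Sigma^{2m,m}y)=\gamma^m\Sigma^{2m,m}P(y)$, the definition of the $S_\alpha$ gives
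\begin{equation}\label{quillen}
\gamma^mP(y)=\gamma^{m+w}y+\sum_{\alpha\neq0}g_\alpha(t)\,S_\alpha(y)\,,\qquad g_\alpha\in L[[t]]\,.
\end{equation}
The sum is finite, and $m$ does not depend on $r$. So we can take for $\xi$ the image of $x$ under \eqref{norm}.
\end{proof}

\section{Cobordism of quadratic cones}

\newpara\label{forms} It is convenient to allow parameters. By a \emph{form over a torus} we mean a quadratic form $\vp$ on $V\otimes_k\cO_T$, where $T$ is a split torus and $V=V'\oplus V''$ is a $k$-vector space, subject to two conditions:
\begin{itemize}
\item $\dim V'\ge4$, and the polar form $b$ of $\vp$ is nonsingular on $V'$ and has radical $V''$;
\item either $V''=0$, or $\mathrm{char}(k)=2$ and $\vp(u)$ is a unit for some $u\in V''$.
\end{itemize}
We put $\delta(\vp)=\dim V'$ in the first case and $\delta(\vp)=\dim V'+1$ in the second. A nondegenerate form over $k$ of dimension $\ge4$ is an example, and for it $\delta(\vp)=\dim\vp$. The \emph{cone} of $\vp$ is
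\[
C_\vp=\{\vp=0\}\subseteq(V\setminus V'')\times T\,.
\]
It is smooth over $T$, with integral fibers.

Let $\mu_2$ act on $C_{\vp\bot\vp}$ by scalars on the second summand, and let $\iota:C_\vp\to C_{\vp\bot\vp}$ be the inclusion of the first summand. The \emph{double} of $\vp$ is the form $\vp^+=\vp\bot\sigma\vp$ over $T\times\Gm$, where $\sigma$ is the new coordinate. The map $(v,v',\tau)\mapsto(v,v'/\tau,\tau^2)$ identifies $(C_{\vp\bot\vp}\times\Gm)/\mu_2$ with $C_{\vp^+}$. So Lemma\;\ref{gen}\,(1) gives
\begin{equation}\label{double}
A_{\mu_2}(C_{\vp\bot\vp};r)/(s)=A(C_{\vp^+})\,.
\end{equation}

\begin{lemma}\label{cone}
Let $\vp$ be a nondegenerate form over $k$ of dimension $\ge4$, and let $i\ge1$. Then $\CH^i(C_\vp)=\CH^i(X_\vp)/h\,\CH^{i-1}(X_\vp)$. If $\dim\vp>2i+2$, this group is killed by a power of $2$, and $\CH^i(X_\vp)=\Z.h^i\oplus\CH^i(X_\vp)_\tors$.
\end{lemma}
\begin{proof}
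The cone is the $\Gm$-torsor of the tautological line bundle on $X_\vp$, whence the first claim. The form splits over an extension whose degree is a power of $2$. There $\CH^i$ of the quadric is $\Z.h^i$ if $\dim\vp>2i+2$ (\cite[\S\,68]{EKM}). A transfer argument gives the rest.
\end{proof}

The next result is the geometric heart of the paper.

\begin{prop}\label{div}
Let $\vp$ be a form over a torus $T$, and put $C=C_\vp$. Let $G=\mu_q$ act on $C_{\vp\bot\vp}$ through its quotient $\mu_2$. Then for every $\xi\in A_G(R(C);r)$ we have
\[
\gamma\cdot\xi|_C\;\in\;L[t]\cdot1\;+\;e^{\delta(\vp)}\cdot\iota^*A_G(C_{\vp\bot\vp};r)\,.
\]
\end{prop}
\begin{proof}
Put $V^\circ=(V\setminus V'')\times T$. Then $R(V^\circ)$ is open in the space of sums $\sum_{0\le i<q}v_iz^i$, where $v_i\in V$ and $z^q=1$. (We omit the factor $T$ from the notation.) Write
\[
\vp\Bigl(\sum v_iz^i\Bigr)=\sum_{0\le i<q}f_i\,z^i\,,\quad\text{so that}\quad f_0=\vp(v_0)+\vp(v_{q/2})+\sum_{0<i<q/2}b(v_i,v_{q-i})\,.
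\]
As $\vp:V^\circ\to\A^1_T$ is smooth, so is $(f_0,\dots,f_{q-1}):R(V^\circ)\to\A^q_T$. Hence the hypersurface $Y=\{f_0=0\}$ of $R(V^\circ)$ is smooth, and $R(C)$ is cut out transversally in $Y$ by $f_1,\dots,f_{q-1}$. These are eigenfunctions for the $q-1$ nontrivial characters of $G$. So the pushforward $\eta\in A_G(Y;r)$ of $\xi$ vanishes outside $R(C)$ and satisfies $\eta|_C=\gamma\cdot\xi|_C$.

Let $H$ be the subspace on which $v_i\in V'$ for all $i\ne0,\,q/2$, and let $\Phi=f_0|_H$. Put $v_+=(v_i)_{0<i<q/2}$ and $v_-=(v_i)_{q/2<i<q}$. Then $\Phi$ is the sum of $\vp\bot\vp$, in the variables $(v_0,v_{q/2})$, and a perfect pairing between $v_+$ and $v_-$. The variety $Y_H=Y\cap H$ is an open subset of $C_\Phi$ containing $C$.

\medskip

\noindent{\bf Step 1.} \emph{The restriction of any $\zeta\in A_G(C_\Phi;r)$ to $C_{\vp\bot\vp}$ lies in $L[t]\cdot1+e^{\dim V'}A_G(C_{\vp\bot\vp};r)$.}

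On the open set $\{v_+\ne0\}$ of $C_\Phi$, the equation $\Phi=0$ is a nontrivial affine condition on $v_-$. So this set is an affine bundle over an open subset of the product of $T$ with a representation of $G$. Its equivariant cobordism is therefore generated by $1$ over $L[t]$. Subtracting an element of $L[t]$, we may assume that $\zeta$ vanishes there.

Now restrict $\zeta$ to the open set where $(v_0,v_{q/2})\notin V''\oplus V''$. In this set the locus $v_+=0$ is the product of $C_{\vp\bot\vp}$ with the space of the $v_-$. It is smooth of the expected codimension, so the top Chern class of its normal bundle is $e^{\dim V'}$ up to a unit. By the Gysin sequence $\zeta$ is a pushforward from this locus, and the self-intersection formula gives the claim.

If $V''=0$, then $Y_H=Y$. We extend $\eta$ to $C_\Phi$ by Prop.\;\ref{basic}\,(1), and Step 1 finishes the proof.

\medskip

\noindent{\bf Step 2.} \emph{If $V''\ne0$, then $\eta|_{Y_H}$ is divisible by $e$.}

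Take $u\in V''$ as in \eqref{forms}, and let $U$ be the representation spanned by the $uz^i$ with $0<i<q/2$. Translation by $\sum c_iuz^i$ preserves $R(V^\circ)$ and $f_0$, and adds $\vp(u)c_i^2$ to $f_{2i}$. So addition defines an equivariant morphism $Y_H\times U\to Y$. On the preimage of $R(C)$ each $c_i^2$ equals a function on $Y_H$, so this preimage is finite over $Y_H$. Lemma\;\ref{finite} gives $\eta|_{Y_H}=e\eta'$.

It remains to extend $\eta'$ to $C_\Phi$ and apply Step 1.
\end{proof}

\section{Test maps and their depth}

Throughout this section $\vp$ is a form over a torus and $C=C_\vp$.

\newpara\label{test} A \emph{test map} for $\vp$ of \emph{height} $n\ge0$ and \emph{degree} $p$ is a nonzero $L$-linear map
\[
\lambda:A(C)\lra\La_n
\]
which lowers the codimension by $p$, commutes with all $S_\alpha$, and satisfies $\lambda(1)=0$. Such a map kills $A^{>p}(C)$.

\begin{lemma}\label{exist}
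\begin{enumerate}
\item If $\vp$ has a test map of degree $p$, then $\CH^i(C)\ne0$ for some $1\le i\le p$.
\item Let $p\ge1$. If $\CH^i(C)=0$ for $0<i<p$ and $\CH^p(C)/2\neq0$, then $\vp$ has a test map of degree $p$ and of some height $n\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise $A(C)$ would be generated by $1$ and $A^{>p}(C)$.

(2) Choose a surjection $\CH^p(C)\to\F_2$. Let $M\subseteq A(C)$ be the submodule generated by $1$, by $A^{>p}(C)$ and by the kernel of $A^p(C)\to\F_2$. It is stable under the $S_\alpha$. By Prop.\;\ref{basic}, the quotient $Q=A(C)/M$ is nonzero and generated by one element of codimension $p$, and this element is killed by all $S_\alpha$ with $\alpha\ne0$. Its annihilator $J$ is thus a proper homogeneous ideal of $L$, stable under the $S_\alpha$. Consider the exact sequence
\[
\Tor^L_1(A(C),\Z_{(2)})\to\Tor_1^L(Q,\Z_{(2)})\to M\otimes_L\Z_{(2)}\to\CH^*(C)\otimes\Z_{(2)}\,.
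\]
In codimensions $\le0$ the first term vanishes. The third is generated there by $1$, so it injects into the fourth. Hence $\Tor_1^L(Q,\Z_{(2)})$ vanishes in codimensions $\le0$, which means that $J$ is generated by elements of dimension $<p$. By \eqref{laz}\,(2) we get $J\subseteq I_n$ as soon as $2^n>p$. The composite $A(C)\to Q\cong L/J\to\La_n$ is a test map.
\end{proof}

\newpara\label{rings} Fix $n\ge0$. Over $\La_n$ write
\[
[2](x)=x^{2^n}g(x)\,,\qquad g(x)=v_n+v_{n+1}x^{2^n}+\cdots\,.
\]
For $q=2^l$ put
\[
\cO_l=\La_n[[t]]/(g(s))\,,\quad\text{where } s=[q/2](t)\,.
\]
In this ring $[q](t)=0$. Since $g(s)\equiv v_n$ modulo $t$, the element $t$ is not a zero divisor in $\cO_l$, and $\cO_l/(t)=\La_{n+1}$ is a domain. So the $t$-adic order, denoted $\ord$, is a valuation on $\cO_l$. The equation $g(s)=0$ gives
\begin{equation}\label{ordv}
\ord(v_n)=2^n\ord(s)\,.
\end{equation}
We write $D$ for $\cO_1=\La_n[[s]]/(g(s))$. It maps to each $\cO_l$.

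\begin{lemma}\label{orders}
Suppose $n\ge1$. In $\cO_l$ the order of $s$ is finite, and
\[
\frac{\ord(e)}{\ord(s)}=\varepsilon_l:=\frac12\sum_{j=1}^{l-1}2^{-nj}\,,\qquad\frac{\ord(\gamma)}{\ord(s)}=1+2\varepsilon_l\,.
\]
\end{lemma}
\begin{proof}
Put $y_j=[2^j](t)$. We show by induction that $\ord(y_j)=2^{(n+1)j}$ for $0\le j\le l-1$. If $j<l-1$, then $y_j^2$ divides $s=y_{l-1}$, so $\ord(y_j)<\ord(s)$. By \eqref{ordv}, the unique term of least order in $g(y_j)$ is $v_{n+1}y_j^{2^n}$. Hence $\ord(y_{j+1})=2^{n+1}\ord(y_j)$.

For odd $i$, the series $[i](x)$ is $x$ times a unit. Exactly $2^{j-1}$ integers $0<i<q/2$ have $2$-adic valuation $l-1-j$, and each contributes $2^{-(n+1)j}$ to $\ord(e)/\ord(s)$. Finally $[q-i](t)=[-i](t)$, so $\gamma$ is $se^2$ times a unit.
\end{proof}

\newpara\label{depth} Let $\lambda$ be a test map of height $n$. Using \eqref{trivial}, we apply $\lambda$ coefficientwise to equivariant classes on $C$. In particular we get a map
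\[
\lambda\iota^*:A_{\mu_2}(C_{\vp\bot\vp})\lra\La_n[[s]]/([2](s))\,.
\]
Let $\fa(\lambda)\subseteq\La_n[[s]]$ be the preimage of the ideal generated by its image. The \emph{depth} $d(\lambda)$ is the least order in $D$ of an element of $\fa(\lambda)$. For $G$ and $\chi$ as in Lemma\;\ref{gen}\,(2), that lemma shows that
\begin{equation}\label{ideal}
\lambda\iota^*A_G(C_{\vp\bot\vp};r)\ \text{ lies in the ideal generated by the }f(c_1(\chi)),\ f\in\fa(\lambda)\,.
\end{equation}

The $S_\alpha$ act on $\La_n[[s]]$, with $s$ treated as a first Chern class, and $\lambda\iota^*$ commutes with them. They preserve the ideals $(s^i)$, $([2](s))$ and $(g(s))$, and
\begin{equation}\label{leading}
S_\alpha(cs^i)\equiv S_\alpha(c)\,s^i\pmod{s^{i+1}}\qquad(c\in\La_n)\,.
\end{equation}

\begin{prop}\label{ineq}
Let $\lambda$ be a test map for $\vp$ of height $n\ge1$ and degree $p$. Then $d(\lambda)$ is finite and
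\[
\delta(\vp)+(2^{n+1}-2)\,d(\lambda)\le2^{n+1}(p+1)\,.
\]
\end{prop}
\begin{proof}
Choose $x\in A^w(C)$ with $\lambda(x)\ne0$ and $w$ maximal. As $A(C)$ is generated by $1$ and classes of positive codimension, $w\ge1$. By maximality $S_\alpha\lambda(x)=0$ for all $\alpha\neq0$. So \eqref{laz}\,(1) gives $\lambda(x)=v_n^c$, where $w+c(2^n-1)=p$.

Fix $l$ and an integer $0\le d\le d(\lambda)$. Take $m$ and $\xi$ as in Prop.\;\ref{power}. We multiply the congruence there by $\gamma$, apply $\lambda$, and pass to $\cO_l/(t^r)$. Since $\lambda$ kills $1$ and $A^{>w}(C)$, Prop.\;\ref{div} and \eqref{ideal} yield
\[
\gamma^{m+w+1}v_n^c\;\in\;\gamma^me^{\delta(\vp)}s^d\,\cO_l+t^r\cO_l\,.
\]
The left side has finite order and does not depend on $r$. Taking $r$ large and using \eqref{ordv} and Lemma\;\ref{orders}, we obtain
\[
(w+1)(1+2\varepsilon_l)+2^nc\;\ge\;\delta(\vp)\,\varepsilon_l+d\,.
\]
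As $l\to\infty$, $\varepsilon_l$ tends to $1/(2^{n+1}-2)$ and the left side tends to $2^n(p+1)/(2^n-1)$. Multiplying by $2^{n+1}-2$ gives the result.
\end{proof}

A test map for $\vp$ gives rise to one for $\vp^+$ in two ways. The first keeps the height and will be used for the upper bound.

\begin{lemma}\label{same}
Let $\lambda$ be a test map for $\vp$ of height $n\ge1$, degree $p$ and depth $d<2^n$. Then for some $0\le a\le d$ the form $\vp^+$ has a test map of height $n$, degree $p+a$ and depth $\ge d+a$.
\end{lemma}
\begin{proof}
Let $a$ be the largest integer with $\fa(\lambda)\subseteq s^a\La_n[[s]]$. Then $a\le d<2^n$, so the coefficient of $s^a$ in $\lambda\iota^*(y)$ is well defined. As a function of $y$ it is not identically zero, and it vanishes on $1$ and on multiples of $s$. By \eqref{double} and \eqref{leading} it defines a test map $\lambda'$ for $\vp^+$ of height $n$ and degree $p+a$.

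To bound the depth of $\lambda'$, let $G=\mu_2\times\mu_2$ act on the four summands of $4\vp=\vp\bot\vp\bot\vp\bot\vp$ through its four characters. Write $s,s'$ for $t_1,t_2$, and fix $r>d+2a$. As in \eqref{double},
\[
A_G(C_{4\vp};r)/(s)=A_{\mu_2}(C_{\vp^+\bot\vp^+};r)\,,
\]
where the variable on the right is $s'$. Lift a given class $y'$ on the right to $y\in A_G(C_{4\vp};r)$, and let $f(s,s')$ represent $\lambda(y|_C)$. Then $\lambda'\iota^*(y')$ is the coefficient of $s^a$ in $f$. We must show that this coefficient has order $\ge d+a$ in the ring $D$, formed with the variable $s'$.

We work in $D[[s]]$. Put $\fm=(s,s')$; the associated graded ring is the factorial ring $\La_{n+1}[s,s']$. The inclusion $C\subseteq C_{4\vp}$ factors through three copies of $C_{\vp\bot\vp}$, one for each nontrivial character of $G$. So by \eqref{ideal}, modulo $\fm^r+([2](s))$ the series $f$ is divisible by each of
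\[
s^a\,,\qquad(s+_Fs')^a\,,\qquad (s')^d\,.
\]
Changing $f$ by an element of $\fm^r+([2](s))$ changes the coefficient of $s^a$ by a multiple of $(s')^{r-a}$. So we may assume that $(s')^d$ divides $f$. In $D[[s]]$ we have $[2](s)=[2](s+_Fs')$, and this element is divisible by $s^a$ and by $(s+_Fs')^a$. Hence the first two divisibilities hold modulo $\fm^r$ alone.

If $f\notin\fm^r$, its leading form is therefore divisible by the pairwise coprime elements $s^a$, $(s+s')^a$ and $(s')^d$. In any case $f\in\fm^{d+2a}$, and the coefficient of $s^a$ has order $\ge d+a$.
\end{proof}

The second way raises the height and will be used for the examples.

\begin{lemma}\label{raise}
Let $\lambda$ be a test map for $\vp$ of height $n\ge0$, degree $p$ and finite depth $d$. Then $\vp^+$ has a test map of height $n+1$ and degree $p+d$.
\end{lemma}
\begin{proof}
Send $y\in A_{\mu_2}(C_{\vp\bot\vp})$ to the class of $\lambda\iota^*(y)$ in $s^dD/s^{d+1}D\cong\La_{n+1}$. This map is nonzero and kills $1$ and the multiples of $s$. By \eqref{double} and \eqref{leading} it induces the required test map.
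\end{proof}

\section{Cycles on projective quadrics of large dimension}

\begin{thm}\label{main}
Let $p\ge1$ and let $\vp$ be a nondegenerate quadratic form over a field of any characteristic. If
\[
\dim\vp>N(p)=\max_{i\ge0}\,2^{i+1}(p+2-2^i)\,,
\]
then $\CH^p(X_\vp)=\Z.h^p$. In particular $\CH^p(X_\vp)_\tors=0$.
\end{thm}
\begin{proof}
By Lemma\;\ref{cone} it suffices to show that $\CH^i(C_\vp)=0$ for $1\le i\le p$. Suppose not. As the function $N$ is increasing, we may assume that $p$ is the least positive integer with $\CH^p(C_\vp)\neq0$. Since $N(p)\ge2p+2$, this group is killed by a power of $2$. So Lemma\;\ref{exist}\,(2) provides a test map $\lambda_0$ of degree $p$ and some height $n\ge1$.

Put $\vp_0=\vp$ and $\vp_{j+1}=\vp_j^+$. Repeated use of Lemma\;\ref{same} gives test maps $\lambda_j$ for $\vp_j$ of height $n$, degree $p_j$ and depth $d_j$. We stop as soon as $d_j\ge2^n$ or $j=n$. We claim that at each stage
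\begin{equation}\label{pj}
p_j\le p+(1-2^{-j})\,d_j\,.
\end{equation}
This is clear for $j=0$. For the inductive step, $p_{j+1}=p_j+a$ and $d_{j+1}\ge d_j+a$ with $a\le d_j$. The last inequality is equivalent to
\[
(1-2^{-j})\,d_j+a\le(1-2^{-j-1})(d_j+a)\,,
\]
and the claim follows.

Let $j$ be the last index and put $i=n-j\ge0$. By Prop.\;\ref{ineq} and \eqref{pj},
\[
\delta(\vp_j)\le2^{n+1}(p+1)-(2^{i+1}-2)\,d_j\,.
\]
Either $d_j\ge2^n$ or $i=0$, and in both cases we may replace $d_j$ by $2^n$ on the right. Thus
\[
\delta(\vp_j)\le2^{n+1}(p+2-2^i)\le2^jN(p)\,.
\]
Now $\delta(\vp_j)$ equals $2^j(\dim\vp-1)+1$ if the characteristic is $2$ and $\dim\vp$ is odd, and equals $2^j\dim\vp$ otherwise. In either case $\dim\vp-1<N(p)$, contrary to the hypothesis.
\end{proof}

\section{Torsion in the critical dimension}

We now show that the bound of Theorem\;\ref{main} cannot be lowered. The examples are products of a bilinear Pfister form with a form of trivial discriminant.

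\begin{lemma}\label{start}
For every $m\ge1$ there are a field extension $K/k$ and a nondegenerate form $\psi$ of dimension $2m+2$ over $K$ that has a test map of height $0$, degree $m$ and depth $\le1$.
\end{lemma}
\begin{proof}
First consider a hyperbolic form of dimension $2m+2$, with a maximal totally isotropic subspace $W$. The cobordism of its quadric is free over $L$, with basis $1,h,\dots,h^m$ together with the classes of a complete flag of linear subspaces of $\bP(W)$. Dividing by $h$, we find for the cone
\[
A(C)=L\cdot1\oplus L\cdot\ell\,,\qquad\ell=[W\setminus\{0\}]\in A^m(C)\,.
\]
Likewise $K_0(C)=\Z\cdot1\oplus\Z\cdot\ell$. Note that $S_\alpha\ell=0$ for $\alpha\ne0$, because $A^{>m}(C)=0$.

Next let $\rho$ be any form of dimension $2m+2$ in $I^2_q$ of a field. Let $\kappa_\rho:A(C_\rho)\to L$ take a class to its coefficient of $\ell$ over a splitting field. This map commutes with the $S_\alpha$. By Swan's theorem (\cite[Thm.\;1]{Swa}), $K_0(X_\rho)$ is the direct sum of a group generated by line bundles $\cO(i)$ and of $K_0$ of the even Clifford algebra, compatibly with field extensions. Hence the coefficients of $\ell$ that come from $K_0(C_\rho)$ are the multiples of the index $\mathrm{ind}(\rho)$ of the Clifford algebra. The natural map $A\to K_0\otimes\Z_{(2)}$ restricts to $\Td$ on $L$, and it is onto because $K_0$ is generated by $1$ and first Chern classes of vector bundles. Therefore
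\begin{equation}\label{todd}
\Td(\mathrm{Im}\,\kappa_\rho)=\mathrm{ind}(\rho)\,\Z_{(2)}\,.
\end{equation}

Choose $K/k$ carrying $m$ quaternion algebras whose tensor product is a division algebra. Add up their norm forms, scaling each new one so that a hyperbolic plane can be cancelled. We obtain $\psi\in I^2_q(K)$ of dimension $2m+2$ and index $2^m$. By \eqref{todd} and \eqref{laz}\,(3), the image of $\kappa_\psi$ is nonzero and contained in $2^mL$. So $\lambda=2^{-m}\kappa_\psi$ is a test map of height $0$ and degree $m$.

Over $K(\sigma)$ the form $\psi^+$ lies in $I^3_q$, so it has index $1$. By \eqref{todd}, some class on its cone has coefficient $c_0\notin2L$. Using Prop.\;\ref{basic}\,(1) and \eqref{double}, lift this class to $y\in A_{\mu_2}(C_{\psi\bot\psi})$. Fix $r>m+1$ and pass to a splitting field of $\psi$, with $W$ as above. Let $\ell'$ be the equivariant class of $(W\oplus W)\setminus\{0\}$. By \eqref{double} and the nilpotence of $s$,
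\[
y=\beta(s)+c(s)\,\ell'\quad\text{with }\beta,c\in L[s]\text{ and }c(0)=c_0\,.
\]
The subvariety $(W\oplus W)\setminus\{0\}$ meets $C_\psi$ in $W\setminus\{0\}$. The excess bundle is the quotient of the second summand by $W$, that is, $m+1$ copies of the nontrivial character. So $\iota^*\ell'=s^{m+1}\ell$, and
\[
2^m\,\lambda\iota^*(y)=c(s)\,s^{m+1}\quad\text{in }D/(s^r)\,.
\]
In $D$ we have $\ord c(s)=0$, and $\ord(2)=1$ by \eqref{ordv}. Hence $\lambda\iota^*(y)$ has order $1$.
\end{proof}

\begin{thm}\label{sharp}
For every field $k$ and every $p\ge1$, there is a nondegenerate form $\vp$ of dimension $N(p)$ over an extension of $k$ such that $\CH^p(X_\vp)$ is not elementary. If $p\ge2$, then $\CH^p(X_\vp)_\tors\neq0$.
\end{thm}
\begin{proof}
Let $i$ be the least index at which the maximum defining $N(p)$ is attained, and put $m=p+1-2^i$. Then $N(p)=2^{i+1}(m+1)$. We have $m\ge1$, since $m=0$ would give the value $2p+2$, which occurs at the index $0$.

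Take $\psi_0=\psi$ as in Lemma\;\ref{start} and put $\psi_{n+1}=\psi_n^+$, so that $\delta(\psi_n)=2^{n+1}(m+1)$. We claim that $\psi_n$ has a test map of height $n$ and degree $\le m+2^n-1$. For $n\le1$ this follows from Lemmas\;\ref{start} and \ref{raise}. If it holds for some $n\ge1$, then Prop.\;\ref{ineq} bounds the depth $d$ of that test map by
\[
(2^{n+1}-2)\,d\le2^{n+1}(m+2^n)-2^{n+1}(m+1)\,.
\]
So $d\le2^n$, and Lemma\;\ref{raise} gives the claim for $n+1$.

Taking $n=i$ and using Lemma\;\ref{exist}\,(1), we see that $\CH^j(C_{\psi_i})\ne0$ for some $1\le j\le p$. Suppose that every fiber of $C_{\psi_i}$ over the base torus had zero Chow groups in codimensions $1,\dots,p$. Then $\CH^j(C_{\psi_i})$ would be generated by pullbacks from the torus, and so would vanish. Hence the fiber $\vp$ of $\psi_i$ at some point of the torus satisfies $\CH^{j'}(C_\vp)\ne0$ for some $1\le j'\le p$.

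This form has dimension $N(p)$. As $N$ is strictly increasing, Theorem\;\ref{main} and Lemma\;\ref{cone} force $j'=p$. So $\CH^p(X_\vp)$ is not elementary. For $p\ge2$ we have $N(p)\ge4p>2p+2$, and the last assertion follows from Lemma\;\ref{cone}.
\end{proof}

\begin{coro}
Let $k$ be a field and let $p\ge1$ and $n>2p+2$. The following are equivalent:
\begin{enumerate}
\item $\CH^p(X_\vp)_\tors=0$ for all nondegenerate forms $\vp$ of dimension $n$ over all extensions of $k$.
\item $n>N(p)$.
\end{enumerate}
\end{coro}
\begin{proof}
If (1) holds for $n$, it holds for $n+1$. This is \cite[(6.2)]{Kar95} in characteristic $\ne2$ and \cite[Lemma\;7.5]{HLS} in characteristic $2$. Now apply Theorems\;\ref{main} and \ref{sharp}.
\end{proof}

\appendix

\section{Power operations in characteristic two}

Here we prove Prop.\;\ref{power} for $k=\F_2$ and $T=\mathrm{Spec}\,k$. The covering $E_r\to B$ is now purely inseparable, so \'etale norms are not available. Let
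\[
\mathrm{Spec}\,\F_2\overset{i}{\lra}\mathrm{Spec}\,\Z_{(2)}\overset{j}{\longleftarrow}\mathrm{Spec}\,\Q
\]
be the inclusions. In this appendix $\MGL$ and $W_w$ are taken over $\Z_{(2)}$, unless a field is indicated.

\begin{lemma}\label{sp}
There is a map of $\MGL$-modules $\mathrm{sp}:j_*\MGL_\Q\to i_*\MGL_{\F_2}$ whose composite with $\MGL\to j_*\MGL_\Q$ is the restriction map.
\end{lemma}
\begin{proof}
For a motivic spectrum $E$ over $\Z_{(2)}$ consider the natural map
\[
\theta_E:\;i^*E\oplus\Sigma^{-1,-1}i^*E\lra i^*j_*j^*E\,.
\]
Its first component is the adjunction map, and its second is the product of the first with the class of $2\in\Gm(\Q)$. Levine's localization theorem gives the purity equivalence $i^!H\Z\simeq\Sigma^{-2,-1}H\Z$, under which the boundary of the class of $2$ is $\pm1$ (see \cite{Spi}). This says that $\theta_{H\Z}$ is an equivalence. By \eqref{HM}, $\theta_E$ is then an equivalence for $E=\MGL_m$.

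Inverting it and projecting to the first summand, we get compatible $\MGL$-linear maps $j_*\MGL_\Q\to i_*i^*\MGL_m$. As $\lim_mi^*\MGL_m=\MGL_{\F_2}$ and $i_*$ preserves limits, they define $\mathrm{sp}$.
\end{proof}

\begin{lemma}\label{lift}
For $w\ge1$, the map of motivic spaces $i^*W_w\to W_{w,\F_2}$ has a section.
\end{lemma}
\begin{proof}
By \cite[\S\,1.3]{EHKSY20}, $\Sigma^{2w,w}\MGL$ is the suspension spectrum of a framed motivic space $M$ over $\Z_{(2)}$. After group completion we may assume that $M$ is grouplike, and then so is $i^*M$. Forgetting framed transfers commutes with $i^*$ (\cite[Lemma\;16]{Hoy21}). Hence the composite $i^*M\to i^*W_w\to W_{w,\F_2}$ is the unit map of the framed space $i^*M$. It is an equivalence, because over a perfect field the suspension spectrum functor is fully faithful on grouplike framed motivic spaces (\cite[Thm.\;3.5.14]{EHKSY21}).
\end{proof}

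\begin{lemma}\label{sheaf}
The presheaf $\mathscr F(Z)=W_{qw,\F_2}(\cR(Z))$ on smooth $\F_2$-varieties is $\A^1$-invariant and satisfies Nisnevich descent.
\end{lemma}
\begin{proof}
The first property holds because $\cR(Z\times\A^1)$ is a vector bundle over $\cR(Z)$. For the second, note that $\cR(\emptyset)=\emptyset$, so it suffices to show that $\cR$ preserves elementary Nisnevich squares. Over $\F_2$ the scheme $\mu_q$ is an infinitesimal thickening of a point. Hence $R(Z')=R(Z)\times_ZZ'$ for $Z'\to Z$ \'etale, and the functor $Z\mapsto R(Z)\times E_r$ preserves such squares. This functor is the base change of $\cR$ along $E_r\to B$. The conditions defining a Nisnevich square descend along this faithfully flat universal homeomorphism.
\end{proof}

\begin{proof}[End of the proof of Prop.\;$\ref{power}$]
The scheme $B=E_r/\mu_q$ is defined and smooth over $\Z_{(2)}$. So is $\cR(\mathcal Z)$ for every smooth quasi-projective $\Z_{(2)}$-scheme $\mathcal Z$, and its formation commutes with base change. The norm \eqref{norm} over $\Q$ and Lemma\;\ref{sp} give maps
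\[
W_w(\mathcal Z)\lra W_{w,\Q}(\mathcal Z_\Q)\lra W_{qw,\Q}(\cR(\mathcal Z)_\Q)\overset{\mathrm{sp}}{\lra}\mathscr F(\mathcal Z_{\F_2})\,,
\]
natural in $\mathcal Z$. This is a map of presheaves $W_w\to i_*\mathscr F$. By Lemma\;\ref{sheaf} it is adjoint to a map of motivic spaces $\nu:i^*W_w\to\mathscr F$.

Now let $Z$ be a smooth $\F_2$-variety and $x\in\MGL^{2w,w}(Z)$. By Lemma\;\ref{lift}, $x$ lifts to a map $\tilde x:Z\to i^*W_w$. We put $\xi=\nu\circ\tilde x$, which is a class on $\cR(Z)$.

The space $W_w$ is a filtered colimit of compact motivic spaces, $i^*$ preserves colimits, and $Z$ is compact. So there are a compact motivic space $Y$ over $\Z_{(2)}$, a class $y:Y\to W_w$ and a map $f:Z\to i^*Y$ with $\tilde x=i^*(y)\circ f$. None of these depends on $r$. By construction, the restriction of $\xi$ to $Z\times B$ is $f^*\mathrm{sp}(P(y_\Q))$.

Apply $\mathrm{sp}$ to the identity \eqref{quillen} for $y_\Q$. The class $\gamma$ and the whole right side are defined over $\Z_{(2)}$. By Lemma\;\ref{sp}, pulling back along $f$ therefore gives
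\[
\gamma^m\cdot\xi|_Z=\gamma^{m+w}x+\sum_{\alpha\ne0}g_\alpha(t)\,S_\alpha(x)\,,
\]
with $m$ independent of $r$. This is the required congruence.
\end{proof}

\end{document}
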